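\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\per}{per}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Sobolev forms on metric spaces and rectifiability]{Sobolev differential forms on metric spaces: a Bourgain--Brezis--Mironescu characterization and rectifiability}
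\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kangasniemi characterized the Sobolev differential forms on a convex domain through their integrals over simplices, and suggested this as a route to Sobolev forms on metric spaces. We show that a compact connected doubling space admits such a simplicial integral exactly when it supports a $p$-Poincar\'e inequality for forms of all degrees, and that the characterization then holds. Our main result is that this inequality, unlike the one for functions, forces a locally contractible space to be rectifiable. On a closed $n$-manifold it forces finite Hausdorff $n$-measure, and also Ahlfors $n$-regularity if the manifold is linearly locally contractible. A self-similar example shows that the topological assumption cannot be dropped.
\end{abstract}

\maketitle

\section{Introduction}

Let $\omega$ be an $L^p$-integrable $k$-form on a bounded convex domain $\Omega\subset\R^n$, where $1<p<\infty$. Integrating $\omega$ over the simplex with vertices $x_0,\dots,x_k$ gives a \emph{$k$-multifunction} $I_\omega$, that is, a function of $k+1$ points. Multifunctions carry the \emph{Alexander--Spanier differential}
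\[
 dF(x_0,\dots,x_{k+1})=\sum_{i=0}^{k+1}(-1)^iF(x_0,\dots,\widehat{x_i},\dots,x_{k+1}).
\]
In \cite{Ka}, Kangasniemi used $dI_\omega$ to extend the theorem of Bourgain, Brezis, and Mironescu \cite{BBM} to forms.

\begin{thm}[\textbf{Kangasniemi}]\label{thm:K}
The form $\omega$ has a weak exterior derivative in $L^p$ if and only if
\[
 \limsup_{\theta\to1^-}\int_{\Omega^{k+2}}\frac{(1-\theta)^{k+1}\abs{dI_\omega(x_0,\dots,x_{k+1})}^p}{(\abs{x_1-x_0}\cdots\abs{x_{k+1}-x_0})^{n+\theta p}}\,dx_0\cdots dx_{k+1}<\infty .
\]
In that case the limit exists and is comparable to $\norm{d\omega}_{L^p(\Omega)}^p$.
\end{thm}

For functions, this characterization extends to doubling metric spaces with a Poincar\'e inequality in the sense of Heinonen and Koskela \cite{HK}; see \cite{Mu,DS}. Such spaces can be far from Euclidean even when they are topological manifolds. Sub-Riemannian manifolds are the classical examples, and Eriksson-Bique and Le Donne \cite{EL} have recently constructed examples of non-integer dimension.

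Since his seminorm only involves metric data, Kangasniemi proposed it as a basis for a theory of Sobolev forms on metric spaces. He also pointed out a difficulty: one has to say which multifunctions are the integrals of forms. For other approaches to forms on non-smooth spaces, see \cite{Gi,PS,HiK}.

In this paper, we determine which doubling spaces admit an integral $\omega\mapsto I_\omega$ with the properties that underlie Theorem \ref{thm:K}, and we prove the characterization on all of them. We then show that these spaces are far more rigid than their counterparts for functions: if they are locally contractible, then they are rectifiable.

\subsection{Integration over simplices in metric spaces}

Throughout, $1<p<\infty$, $X$ is a compact connected metric space with more than one point, and $\mu$ is a doubling measure on $X$. We write $\abs{x-y}$ for the distance. We fix a \emph{cotangent structure} on $X$. This is a measurable bundle $T^*X$ of Euclidean spaces of bounded dimension, together with a linear map $f\mapsto df$ from Lipschitz functions to sections, such that countably many sections $df$ span almost every fiber, and
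\begin{equation}\label{eq:structure}
 \abs{df}(x)\le C\Lip f(x):=C\limsup_{y\to x}\frac{\abs{f(y)-f(x)}}{\abs{y-x}}\quad\text{for a.e.\ }x.
\end{equation}
The main example is Cheeger's cotangent bundle \cite{Ch}.

Let $\cA^*$ be the algebraic de Rham complex of the real algebra of Lipschitz functions. Thus a \emph{Lipschitz form} $\omega\in\cA^k$ is a finite formal sum of terms $f_0\,df_1\wedge\dots\wedge df_k$, subject to the usual rules. It has a value in $L^\infty(\wedge^kT^*X)$, and norms always refer to this value. We say that $X$ supports a \emph{$p$-Poincar\'e inequality for forms} if there are $C,\lambda\ge1$ and $r_0>0$ such that
\begin{equation}\label{eq:PI}
 \inf_\beta\norm{\omega-\beta}_{L^p(B)}\le Cr\norm{d\omega}_{L^p(\lambda B)}
\end{equation}
for all $k\ge0$, all $\omega\in\cA^k$, and all balls $B$ of radius $r\le r_0$. Here $\beta$ ranges over $d\cA^{k-1}$ if $k\ge1$, and over the constants if $k=0$.

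On convex bodies and closed Riemannian manifolds, \eqref{eq:PI} follows from the work of Iwaniec and Lutoborski \cite{IL}. For $k=0$ and Cheeger's bundle, it is the usual Poincar\'e inequality; see \cite{Ke}. Conversely, a standard telescoping argument shows that the case $k=0$ implies $\Lip f\le C\abs{df}$ a.e., so any structure satisfying \eqref{eq:PI} is equivalent to Cheeger's.

An $L^p$-form $\tau$ is a \emph{weak exterior derivative} of an $L^p$-form $\omega$ if there are Lipschitz forms $\omega_j$ with $\omega_j\to\omega$ and $d\omega_j\to\tau$ in $L^p$. We then write $\omega\in W^{d,p}(\wedge^kT^*X)$ and $\tau=d\omega$. Let $\cN^k$ be the space of $k$-forms which are weak exterior derivatives of zero, with $\cN^0=\{0\}$, and put $\norm{\omega}_*=\dist_{L^p}(\omega,\cN^k)$. Then $\norm{d\omega}_*$ is well defined. In the Euclidean case $\cN^k=\{0\}$, and these are the usual notions.

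For a measurable $k$-multifunction $F$ and radii $\br=(r_1,\dots,r_k)$, let
\[
 \cE_\br(F;B)=\int_B\fint_{B(x_0,r_1)}\!\!\cdots\fint_{B(x_0,r_k)}\frac{\abs{F(x_0,\dots,x_k)}^p}{(r_1\cdots r_k)^p}\,d\mu(x_k)\cdots d\mu(x_0).
\]
An \emph{integration map} at scale $R_0>0$ is a linear assignment of an alternating measurable $k$-multifunction $I_\omega$, defined a.e., to each $\omega\in L^p(\wedge^kT^*X)$, $k\ge0$, such that:
\begin{enumerate}[label=(I\arabic*)]
\item\label{I1} $I_f=f$ for functions $f$;
\item\label{I2} if $\omega\in\cA^k$, then $dI_\omega=I_{d\omega}$ on a.e.\ tuple of diameter less than $R_0$;
\item\label{I3} $\cE_\br(I_\omega;B)\le C\int_{CB}\abs{\omega}^p\,d\mu$ for all $\br$ and all balls $B$ of radius at least $\max_ir_i$.
\end{enumerate}
Condition \ref{I2} is Stokes' theorem. Condition \ref{I3} says that, on average, the size of a simplex is at most a constant times the product of the edge lengths at one vertex. On a convex body, the map of Theorem \ref{thm:K} has these properties.

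Finally, we fix $R\in(0,R_0/2]$ and define the metric version of Kangasniemi's seminorm by
\[
 \norm{F}^p_{L^pM^k}=\limsup_{\theta\to1^-}\int_{\{\abs{x_i-x_0}<R\}}\frac{(1-\theta)^k\abs{F(x_0,\dots,x_k)}^p\,d\mu^{k+1}}{\prod_{i=1}^k\abs{x_i-x_0}^{\theta p}\,\mu(B(x_0,\abs{x_i-x_0}))}.
\]
We write $[F]_{L^pM^k}$ for the version with a lower limit.

\begin{thm}\label{thm:BBM}
The following conditions are equivalent.
\begin{enumerate}[label=(\roman*)]
\item $X$ supports a $p$-Poincar\'e inequality for forms.
\item $X$ admits an integration map at some scale.
\end{enumerate}
Moreover, for every integration map and every $\omega\in L^p(\wedge^kT^*X)$, the quantities $[I_\omega]_{L^pM^k}$ and $\norm{I_\omega}_{L^pM^k}$ are uniformly comparable to $\norm{\omega}_*$, and
\[
 \omega\in W^{d,p}(\wedge^kT^*X)\iff\norm{dI_\omega}_{L^pM^{k+1}}<\infty\iff[dI_\omega]_{L^pM^{k+1}}<\infty .
\]
When the last two quantities are finite, they are uniformly comparable to $\norm{d\omega}_*$.
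\end{thm}

\subsection{The main result in locally contractible spaces}

Recall that $X$ is \emph{locally contractible} if every neighborhood $U$ of a point contains a neighborhood of that point which is contractible in $U$. This condition is purely topological. We write $\dim X$ for the topological dimension.

\begin{thm}\label{thm:main}
Suppose that $X$ is locally contractible and supports a $p$-Poincar\'e inequality for forms. Then $\mu$-almost all of $X$ is covered by countably many compact sets $F_i$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $F_i$ is bi-Lipschitz equivalent to a subset of $\R^{n_i}$, where $1\le n_i\le\dim X$.
\item On $F_i$, the measures $\mu$ and $\cH^{n_i}$ are comparable.
\end{enumerate}
Moreover, $\cN^k=\{0\}$ for all $k$, so weak exterior derivatives are unique and $\norm{\cdot}_*$ is the $L^p$-norm.
\end{thm}

Known rectifiability results for spaces with a Poincar\'e inequality use additional metric information, such as a Euclidean embedding \cite{Ch}, or $n$-dimensional density bounds together with $n$-dimensional charts \cite{BL}. In Theorem \ref{thm:main}, the density bounds and the integrality of the dimensions are conclusions. Since $\dim X$ is at most the Hausdorff dimension, we obtain the following.

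\begin{cor}
If in addition $\mu$ is Ahlfors $Q$-regular, then $Q=\dim X$.
\end{cor}

More can be said for manifolds. Recall that $X$ is \emph{linearly locally contractible} if every small ball $B$ is contractible in $CB$, for a fixed $C$.

\begin{thm}\label{thm:manifold}
Suppose that $X$ is a closed topological $n$-manifold which supports a $p$-Poincar\'e inequality for forms.
\begin{enumerate}[label=(\roman*)]
\item $X$ is countably $\cH^n$-rectifiable, $\cH^n(X)<\infty$, and $\mu$ and $\cH^n$ are mutually absolutely continuous.
\item If $X$ is linearly locally contractible, then $\cH^n$ is Ahlfors $n$-regular, and $\mu=w\cH^n$ for a Muckenhoupt $A_p$-weight $w$.
\end{enumerate}
\end{thm}

Thus a closed $n$-manifold of infinite $\cH^n$-measure admits no integration map, whatever the doubling measure and the exponent. Semmes \cite{Se} proved that oriented, linearly locally contractible, Ahlfors $n$-regular $n$-manifolds support a Poincar\'e inequality for functions; see also the work of Basso, Marti, and Wenger \cite{BMW}. The examples mentioned above show that $n$-regularity is not necessary for that inequality. By part (ii), it is necessary once forms of all degrees are included.

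\subsection{Spaces that are not locally contractible}

The inequality \eqref{eq:PI} alone does not imply rectifiability. In particular, Theorem \ref{thm:BBM} applies to some fractals.

\begin{thm}\label{thm:example}
There is a compact geodesic space $X$ with a doubling measure $\mu$ which supports a $p$-Poincar\'e inequality for forms for every $p\in(1,\infty)$, and for which
\[
 \lim_{r\to0}\frac{\log\mu(B(x,r))}{\log r}=\frac{17}{8}\quad\text{for $\mu$-a.e.\ }x\in X.
\]
\end{thm}

The space is a variant of the inverse limits which Schioppa used to construct unrectifiable normal currents; see \cite{Sc} and the references there.

We briefly explain the role of topology in Theorem \ref{thm:main}. Near a typical point, let $n$ be the largest dimension of a non-vanishing normal current. We show that such a current can be made locally closed, and that it then pairs non-trivially with an integral cocycle at every small scale $r$. This pairing is at most a constant times $\mu(B(x,r))/r^n$. Local contractibility confines all these cocycles to one lattice, which yields a lower density bound. In the example, the pairings can instead be halved infinitely often.

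Several of our tools are borrowed. We use Whitney forms \cite{Wh} and a quantitative form of Weil's double complex argument \cite{We}. The construction of $I_\omega$ is modeled on Whitney-type extension from doubling spaces, as in \cite{LN}. A description of the Poincar\'e inequality for functions by normal $1$-currents appears in \cite{FO}. The passage from density bounds to charts adapts the slicing argument of Jerrard and of Ambrosio and Kirchheim \cite[Section 7]{AK}.

\section{Preliminaries}

We put $q=p/(p-1)$ and $\norm{\cdot}_p=\norm{\cdot}_{L^p(X)}$. The constants in $\lesssim$ and $\approx$ depend only on $p$, on $X$ and its structure, and on the constants in \eqref{eq:PI} or \ref{I3}. A radius is \emph{small} if it is less than a suitable multiple of $r_0$ or $R_0$. We write $B(A,r)$ for the open $r$-neighborhood of a set $A$, and $V\Subset U$ if $\overline V\subset U$.

Since $X$ is connected and $\mu$ is doubling, $\mu$ has no atoms. We use the Lebesgue differentiation theorem freely, as well as the following consequence of Fubini's theorem:
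\begin{equation}\label{eq:fubini}
 \int_A\fint_{B(x,s)}u\,d\mu\,d\mu(x)\lesssim\int_{B(A,s)}u\,d\mu\qquad\text{for }u\ge0.
\end{equation}

Let $\Phi=(\phi_1,\dots,\phi_n)$ be Lipschitz and $\psi\in C^1(\R^n)$. Applying \eqref{eq:structure} to $\psi\circ\Phi-\sum a_i\phi_i$ with rational $a_i$ gives the chain rule for $\psi\circ\Phi$, and in particular the Leibniz rule. Moreover, $df=0$ a.e.\ on $\{f=0\}$, because $\Lip f$ vanishes at the density points of this set. The values of Lipschitz forms are dense in $L^p(\wedge^kT^*X)$.

\subsection{Currents}

A \emph{$k$-current} is an element $T\in L^q(\wedge^kT^*X)$, acting on forms by $T(\omega)=\int\langle T,\omega\rangle\,d\mu$. It is \emph{normal} if $k=0$, or if there is a $(k-1)$-current $\partial T$ with $\partial T(\omega)=T(d\omega)$ for all $\omega\in\cA^{k-1}$. A normal current is \emph{closed in} an open set $U$ if $k=0$ or if $\partial T=0$ a.e.\ in $U$. It is a \emph{cycle} if $\partial T=0$; for $k=0$ we require $T(1)=0$ instead.

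For $\alpha\in\cA^j$ with $j\le k$, we put $(T\res\alpha)(\omega)=T(\alpha\wedge\omega)$. If $T$ is normal, then so is $T\res\alpha$, and for $j<k$ we have
\begin{equation}\label{eq:leibniz}
 \partial(T\res\alpha)=(-1)^j(\partial T\res\alpha-T\res d\alpha).
\end{equation}

\begin{lemma}\label{lem:dual}
\begin{enumerate}[label=(\alph*)]
\item A form $\tau$ is a weak exterior derivative of $\omega$ if and only if $T(\tau)=\partial T(\omega)$ for all normal $T$. Moreover, $\norm{\omega}_*$ is the supremum of $T(\omega)$ over normal $T$ with $\norm{T}_q\le1$.
\item The inequality \eqref{eq:PI} holds if and only if
\begin{equation}\label{eq:dualPI}
 \abs{T(\omega)}\le Cr\norm{T}_q\norm{d\omega}_{L^p(\lambda B)}
\end{equation}
for all cycles $T$ that vanish outside $B$. If this holds for all $\omega$, then each such $T$ equals $\partial Y$ for a normal current $Y$ that vanishes outside $\lambda B$ and satisfies $\norm{Y}_q\le Cr\norm{T}_q$.
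\end{enumerate}
\end{lemma}

\begin{proof}
The annihilator of $\{(\alpha,d\alpha):\alpha\in\cA^k\}$ consists of the pairs $(-\partial T,T)$ with $T$ normal. The first claim of (a) therefore follows from the Hahn--Banach theorem. In particular, $\cN^k$ is the annihilator of the normal $k$-currents, which gives the second claim.

Similarly, the annihilator in $L^q(B)$ of the forms $\beta$ in \eqref{eq:PI} consists of the cycles that vanish outside $B$. This gives the equivalence in (b). By \eqref{eq:dualPI}, the functional $d\omega|_{\lambda B}\mapsto T(\omega)$ is well defined and bounded, and we let $Y$ be a norm-preserving extension of it.
\end{proof}

Repeated filling produces a substitute for simplices.

\begin{lemma}\label{lem:simplices}
Assume \eqref{eq:PI}. Let $K$ be a simplicial complex of bounded dimension, with a ball $B_v$ of small radius $r_v$ assigned to each vertex $v$. Suppose that $r_w\lesssim r_v$ and $B_w\subset CB_v$ for adjacent vertices. Then there is a chain map $\sigma\mapsto T_\sigma$ from the oriented chains of $K$ to normal currents such that $T_v(f)=\fint_{B_v}f\,d\mu$, and
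\[
 T_\sigma=0\text{ outside }CB_v,\qquad\norm{T_\sigma}_q\lesssim r_v^k\,\mu(B_v)^{-1/p}
\]
whenever $v$ is a vertex of the $k$-simplex $\sigma$.
\end{lemma}

\begin{proof}
We use induction on $k$. The current $T_{\partial\sigma}$ is a cycle, and we let $T_\sigma$ be the filling given by Lemma \ref{lem:dual}(b).
\end{proof}

\subsection{Whitney forms}

Let $(\varphi_a)_{a\in N}$ be a finite Lipschitz partition of unity. The \emph{Whitney form} of a function $c\colon N^{k+1}\to\R$ is
\[
 Wc=\sum c(a_0,\dots,a_k)\,\varphi_{a_0}\,d\varphi_{a_1}\wedge\dots\wedge d\varphi_{a_k}.
\]
Since $\sum\varphi_a=1$ and $\sum d\varphi_a=0$, we have $dWc=Wdc$.

Let $(\varphi'_a)_{a\in N'}$ be a second partition, and let $c$ be defined on tuples from $N\sqcup N'$. Take the Whitney form of $c$ on $X\times[0,1]$ for the partition consisting of the functions $(1-t)\varphi_a$ and $t\varphi'_a$. Write it as $\alpha_t+dt\wedge\beta_t$, where $\alpha_t$ and $\beta_t$ are polynomial in $t$, and put $Hc=\int_0^1\beta_t\,dt$. Comparing the $dt$-components in $dW=Wd$ gives
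\begin{equation}\label{eq:homotopy}
 W'c-Wc=dHc+Hdc .
\end{equation}
The values of $Wc$ and $Hc$ at a point $x$ only involve indices whose functions have $x$ in their support. If both partitions are $C/r$-Lipschitz and have bounded overlap, then $\abs{Wc}\lesssim r^{-k}\max\abs{c}$ and $\abs{Hc}\lesssim r^{1-k}\max\abs{c}$ at $x$, with the maxima taken over tuples of such indices.

For each $r>0$, we fix a maximal $r$-separated set $N_r\subset X$ and a nearest point map $\pi_r\colon X\to N_r$. We also fix a $C/r$-Lipschitz partition of unity $(\varphi^r_a)_{a\in N_r}$ with $\varphi_a^r$ supported in $B(a,2r)$, and denote its Whitney map by $W_r$.

\section{Integration maps}

In this section we prove Theorem \ref{thm:BBM}.

\subsection{Construction}

Although $X$ need not contain any simplices, the probability measures on $X$ form a convex set. We extend forms to this set and integrate there.

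\begin{prop}\label{prop:construct}
If $X$ supports a $p$-Poincar\'e inequality for forms, then it admits an integration map.
\end{prop}

\begin{proof}
Fix a small $R_0$. For a probability measure $\nu$ on $X$, let
\[
 \rho_a(\nu)=\int\abs{a-x}\,d\nu(x),\qquad h(\nu)=\min_{a\in X}\rho_a(\nu).
\]
Note that $\abs{a-b}\le\rho_a+\rho_b$. For $v=(a,r)$ with $r=2^{-j}R_0$, $j\ge0$, and $a\in N_r$, we define $B_v=B(a,r)$ and
\[
 Z_v=\{h\ge r/2,\ \rho_a\le4r\},\qquad\tilde\psi_v=r^{-1}\bigl(\min\{h-r/2,\,4r-\rho_a\}\bigr)_+ .
\]
On $Z_v$ we have $h\approx r$. By the doubling property, the nerve $K$ of the sets $Z_v$ satisfies the assumptions of Lemma \ref{lem:simplices}, which gives currents $T_\sigma$. We put $T_\sigma=0$ for tuples $\sigma$ that are not simplices of $K$.

If $0<h(\nu)<R_0$, we may choose $r$ with $r\le h(\nu)<2r$ and then $a\in N_r$ with $\rho_a(\nu)<3r$. Thus $\sum_v\tilde\psi_v\ge1/2$ on $\{0<h<R_0\}$, and we let $\psi_v=\tilde\psi_v/\sum_w\tilde\psi_w$ there.

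Let $x_0,\dots,x_l$ be distinct points, where $l\ge1$, and suppose that their diameter $D$ is less than $R_0$. For $t$ in the standard simplex $\Delta_l$, put $\nu_t=\sum t_i\delta_{x_i}$, where $t_0=1-t_1-\dots-t_l$. We regard $h$ and $\psi_v$ as functions of $t$. Then
\begin{equation}\label{eq:h}
 D\min_it_i\le h\le\max_i\abs{x_i-x_0},\qquad\abs{\partial_{t_i}\psi_v}\lesssim\abs{x_i-x_0}/h,
\end{equation}
and $h$ vanishes only at the vertices of $\Delta_l$. Away from the vertices, a form $\omega\in L^p(\wedge^kT^*X)$ thus determines a locally finite sum
\[
 \tilde\omega=\sum T_{(v_0,\dots,v_k)}(\omega)\,\psi_{v_0}\,d\psi_{v_1}\wedge\dots\wedge d\psi_{v_k}.
\]
For $l=k\ge1$, we define $I_\omega(x_0,\dots,x_k)=\int_{\Delta_k}\tilde\omega$, and we let $I_\omega=0$ on all other tuples. We also put $I_f=f$. Then $I_\omega$ is alternating, measurable, and linear in $\omega$; the next estimate shows that the integral converges for a.e.\ tuple.

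We verify \ref{I3}. Given $t$, choose $i$ with $t_i\ge1/(k+1)$. If $\nu_t\in Z_{(a,r)}$, then $\abs{a-x_i}\le(k+1)\rho_a\lesssim h$. By Lemma \ref{lem:simplices} and \eqref{eq:h},
\[
 \abs{\tilde\omega}^p\lesssim\prod_{i=1}^k\abs{x_i-x_0}^p\sum_{i=0}^k\fint_{B(x_i,Ch)}\abs{\omega}^p\,d\mu\qquad\text{on }\Delta_k .
\]
Suppose that $\abs{x_i-x_0}<r_i$ for all $i$, and let $s=\max_ir_i$. The product above is then at most $(r_1\cdots r_k)^pD/s$. By \eqref{eq:h}, we have $h\le s$, and the set $\{h\le2^{-j}s\}\subset\Delta_k$ has measure at most $C2^{-j}s/D$. Hence Jensen's inequality yields
\[
 \frac{\abs{I_\omega(x_0,\dots,x_k)}^p}{(r_1\cdots r_k)^p}\lesssim\sum_{i=0}^k\sum_{j=0}^\infty2^{-j}\fint_{B(x_i,C2^{-j}s)}\abs{\omega}^p\,d\mu .
\]
Now \ref{I3} follows from \eqref{eq:fubini}.

For \ref{I2}, let $\omega\in\cA^k$ and $l=k+1$. Since $T_{\partial\sigma}(\omega)=T_\sigma(d\omega)$, the identity $dW=Wd$ gives $d\tilde\omega=\widetilde{d\omega}$. We apply Stokes' theorem for Lipschitz forms on the polytope $\{t\in\Delta_{k+1}:\max_it_i\le1-\eps\}$. As $\abs{T_\sigma(\omega)}\lesssim h^k\norm{\omega}_\infty$, the form $\tilde\omega$ and its restrictions to the faces are bounded independently of $\eps$. The form $\widetilde{d\omega}$ is bounded for the same reason. If $k\ge1$, the faces $\{t_i=1-\eps\}$ therefore contribute nothing as $\eps\to0$. If $k=0$, then $\tilde\omega$ tends to $\omega(x_i)$ at the $i$th vertex. In both cases we obtain $I_{d\omega}=dI_\omega$.
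\end{proof}

\subsection{Recovering a form from its integrals}

In the rest of this section, $I$ is an arbitrary integration map, and we do not assume \eqref{eq:PI}. Taking large radii in \ref{I3} shows that $I$ is bounded from $L^p$-forms to $L^p(X^{k+1})$.

Let $\br=(r_0,\dots,r_k)$ with $r_0\le\dots\le r_k$; in this subsection and the next, $r_0$ denotes the first entry of $\br$. For an integrable $k$-multifunction $F$ and points $a_i\in N_{r_i}$, let $\bar F(a_0,\dots,a_k)$ be the average of $F$ over $\prod_iB(a_i,r_i)$. We define
\[
 P_\br F=\sum\bar F(a_0,\dots,a_k)\,\varphi^{r_0}_{a_0}\,d\varphi^{r_1}_{a_1}\wedge\dots\wedge d\varphi^{r_k}_{a_k}\in\cA^k,
\]
and we write $\br'=(r_1,\dots,r_k)$. As for Whitney forms, a coefficient that is independent of $a_i$ disappears when it is summed against $d\varphi^{r_i}_{a_i}$. This has two consequences. First,
\begin{equation}\label{eq:Pd}
 P_\br dG=dP_{\br'}G
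\end{equation}
for $(k-1)$-multifunctions $G$. Second, when computing $dP_\br F$ at a point $x$, we may replace $F$ by $dF(x,\cdot)$. The balls $B(a_i,r_i)$ that contribute at $x$ lie in $B(x,3r_i)$, and hence in $B(y,6r_i)$ for every $y\in B(x,3r_0)$. Thus Jensen's inequality and \eqref{eq:fubini} give
\begin{equation}\label{eq:Pbound}
 \norm{P_\br F}^p_{L^p(B)}\lesssim\cE_{6\br'}(F;2B),\qquad\norm{dP_\br F}_p^p\lesssim\cE_{6\br}(dF;X)
\end{equation}
for balls $B$ of radius at least $6r_k$.

\begin{lemma}\label{lem:recover}
If $T$ is a normal $k$-current and $\omega\in L^p(\wedge^kT^*X)$, then $T(P_\br I_\omega)\to T(\omega)$ as $r_k\to0$.
\end{lemma}

\begin{proof}
By \eqref{eq:Pbound} and \ref{I3}, we have $\norm{P_\br I_\omega}_{L^p(B)}\lesssim\norm{\omega}_{L^p(CB)}$ for balls $B$ of radius $6r_k$. Summing over a cover of bounded overlap shows that the operators $\omega\mapsto P_\br I_\omega$ are uniformly bounded on $L^p$. If $f$ is Lipschitz, we may apply the same local bound to $(f-f(x))\omega$, where $x$ is the center of $B$. Summing again gives
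\begin{equation}\label{eq:commutator}
 \norm{P_\br I_{f\omega}-fP_\br I_\omega}_p=O(r_k).
\end{equation}

We now use induction on $k$. By uniform boundedness, it suffices to treat Lipschitz forms, and the case $k=0$ is clear from \ref{I1}. Let $\omega=f\,d\eta$ with $\eta\in\cA^{k-1}$, and let $S=T\res f$. By \eqref{eq:commutator}, \ref{I2}, and \eqref{eq:Pd},
\[
 T(P_\br I_\omega)=S(P_\br dI_\eta)+o(1)=\partial S(P_{\br'}I_\eta)+o(1).
\]
By the induction hypothesis, this tends to $\partial S(\eta)=T(\omega)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:BBM}}

\begin{prop}\label{prop:converse}
If $X$ admits an integration map, then it supports a $p$-Poincar\'e inequality for forms.
\end{prop}

\begin{proof}
Let $B$ be a ball of small radius $r$, let $\omega\in\cA^k$, and let $T$ be a $k$-cycle that vanishes outside $B$. Put $s_j=2^{-j}r$. We consider a sequence of partitions of unity with attached balls. The zeroth is $\{1\}$, with the ball $B$. For $j\ge1$, the $j$th is $(\varphi^{s_j}_a)$, with the balls $B(a,s_j)$. Let $c$ be the function given by the averages of $I_\omega$ over products of attached balls, and let $H_j$ be the homotopy \eqref{eq:homotopy} between the partitions $j$ and $j+1$.

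Averaging commutes with $d$, so \ref{I2} gives
\[
 \abs{H_jdc}(y)\lesssim s_j^{-k}\fint_{B(y,3s_j)^{k+2}}\abs{I_{d\omega}}\,d\mu^{k+2}\qquad\text{for a.e.\ }y\in B.
\]
By \eqref{eq:fubini} and \ref{I3}, it follows that $\norm{H_jdc}_{L^p(B)}\lesssim s_j\norm{d\omega}_{L^p(CB)}$. The cycle $T$ annihilates exact forms, as well as the Whitney form of the zeroth partition, which is zero or a constant. Summing \eqref{eq:homotopy}, we get
\[
 \abs{T(P_{(s_m,\dots,s_m)}I_\omega)}\le\sum_{j<m}\abs{T(H_jdc)}\lesssim r\norm{T}_q\norm{d\omega}_{L^p(CB)}.
\]
Letting $m\to\infty$ and using Lemma \ref{lem:recover}, we obtain \eqref{eq:dualPI}.
\end{proof}

Propositions \ref{prop:construct} and \ref{prop:converse} give the equivalence in Theorem \ref{thm:BBM}. It remains to treat the seminorms.

\begin{proof}[Proof of the remaining claims]
For $\theta\ge1/2$ and $0<t<R$, the quantity $t^{-\theta p}/\mu(B(x,t))$ is comparable to the sum of $r^{-\theta p}/\mu(B(x,r))$ over those $r=2^{-j}R$, $j\ge0$, which exceed $t$. The integral in the definition of $\norm{F}_{L^pM^k}$ is therefore comparable to
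\[
 \sum_{\br}m_\theta(r_1)\cdots m_\theta(r_k)\,\cE_\br(F;X),\qquad m_\theta(r)=(1-\theta)r^{(1-\theta)p},
\]
where each $r_i$ ranges over the numbers $2^{-j}R$. As $\theta\to1^-$, each $m_\theta(r)$ tends to zero, while their sum tends to $1/(p\log2)$. Hence
\begin{equation}\label{eq:sandwich}
 \liminf_{\br\to0}\cE_\br(F;X)\lesssim[F]^p_{L^pM^k}\le\norm{F}^p_{L^pM^k}\lesssim\sup_{r_i\le R}\cE_\br(F;X).
\end{equation}

By continuity, \ref{I2} extends to weak exterior derivatives. In particular, if $\tau\in\cN^k$, then $I_\tau$ vanishes on a.e.\ tuple of diameter less than $R_0$. Thus \eqref{eq:sandwich} and \ref{I3} give $\norm{I_\omega}_{L^pM^k}\lesssim\norm{\omega}_*$.

For alternating $F$, the quantity $\cE_\br(F;X)$ is symmetric in the radii, so the lower limit in \eqref{eq:sandwich} may be taken over ordered tuples. By \eqref{eq:Pbound}, we have $\liminf_{\br\to0}\norm{P_\br I_\omega}_p\lesssim[I_\omega]_{L^pM^k}$. Lemmas \ref{lem:recover} and \ref{lem:dual}(a) now give $\norm{\omega}_*\lesssim[I_\omega]_{L^pM^k}$. Applying both bounds to $d\omega$ proves the claims for $\omega\in W^{d,p}(\wedge^kT^*X)$.

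Finally, suppose that $[dI_\omega]_{L^pM^{k+1}}<\infty$. By \eqref{eq:sandwich} and \eqref{eq:Pbound}, the forms $dP_\br I_\omega$ converge weakly in $L^p$ to a form $\tau$ along some sequence $\br\to0$. For normal $T$, Lemma \ref{lem:recover} gives $T(\tau)=\lim\partial T(P_\br I_\omega)=\partial T(\omega)$. By Lemma \ref{lem:dual}(a), $\tau$ is a weak exterior derivative of $\omega$.
\end{proof}

\section{Periods of normal currents}

In this section and the next, we assume that $X$ supports a $p$-Poincar\'e inequality for forms.

For open $U\subset X$, we let $H^k_c(U;\Z)$ and $H^k_c(U;\R)$ denote Alexander--Spanier cohomology with compact supports; see \cite[Chapter 6]{Sp}. These are the \v Cech groups of the pair $(X,X\setminus U)$. They vanish for $k>\dim X$, and $H^k_c(U;\R)=H^k_c(U;\Z)\otimes\R$.

We call a $k$-multifunction $F$, not necessarily measurable, an \emph{$s$-cocycle in $U$} if the following holds on tuples of diameter at most $s$: $dF$ vanishes, and $F$ vanishes whenever the tuple meets $B(X\setminus U,s)$. Every $s$-cocycle in $U$ defines a class in $H^k_c(U;\R)$. Conversely, every class is represented by an alternating $s$-cocycle for all sufficiently small $s$.

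Let $T$ be a normal $k$-current that is closed in $U$. We define its \emph{period} on the class of an $s$-cocycle $F$ in $U$ by
\[
 \per_T[F]=T(W_rF),\qquad r\le s/4 .
\]
This is independent of $r$. Indeed, in \eqref{eq:homotopy} the form $HdF$ vanishes a.e., while $HF$ vanishes a.e.\ outside $U$, so that $T(dHF)=\partial T(HF)=0$. If $F=dG$ near the diagonal and $G$ has compact support in $U$, then $T(W_rF)=\partial T(W_rG)=0$ for small $r$. Thus $\per_T$ is a linear functional on $H^k_c(U;\R)$.

Let $K_r$ be the complex whose simplices are the subsets of $N_r$ of diameter at most $10r$. The next lemma will fix two constants $L$ and $M$. Put $\Lambda=L+20$, and let $\cZ^k(x,r)$ be the set of integral $k$-cocycles $z$ of $K_r$ with $\abs{z}\le M$ which vanish on all simplices with no vertex in $B(x,Lr)$. For such a $z$, the multifunction $z\circ\pi_r$ is an $8r$-cocycle in $B(x,\Lambda r)$, whose class we denote by $[z]$. If $T$ is closed in this ball, then
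\begin{equation}\label{eq:periodbound}
 \abs{\per_T[z]}=\abs{T(W_rz)}\lesssim r^{-k}\int_{B(x,\Lambda r)}\abs{T}\,d\mu .
\end{equation}

We first show that a current whose periods vanish at one scale has a local filling at that scale.

\begin{lemma}\label{lem:fill}
There are constants $L$ and $M$ with the following property. Let $r$ be small, and let $S$ be a normal $k$-current which is closed in $B(x,\Lambda r)$. Suppose that $S(W_rz)=0$ for all $z\in\cZ^k(x,r)$. Then there is a normal $(k+1)$-current $Y$ such that
\[
 \partial Y=S\text{ a.e.\ in }B(x,r),\qquad\norm{Y}_q\lesssim r\norm{S}_{L^q(B(x,\Lambda r))}.
\]
\end{lemma}

\begin{proof}
Let $\Sigma$ be the set of ordered simplices of $K_r$ that have a vertex in $B(x,Lr)$, and put $A=\norm{S}_{L^q(B(x,\Lambda r))}$. For $\sigma=(a_0,\dots,a_j)\in\Sigma$, let $e_\sigma$ be the elementary alternating cochain, and write $a\sigma=(a,a_0,\dots,a_j)$. Sums over $a$ run over those vertices for which $a\sigma$ is a simplex, and then $a\sigma\in\Sigma$. We have $de_\sigma=\sum_ae_{a\sigma}$. By \eqref{eq:leibniz}, the $(k-j)$-currents $S_\sigma=(-1)^{j(j+1)/2}S\res W_re_\sigma$ satisfy
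\[
 \norm{S_\sigma}_q\lesssim r^{-j}A\quad(j\le k),\qquad\partial S_\sigma=\sum_aS_{a\sigma}\quad(j<k).
\]

The cochains supported on $\Sigma$ form a complex. Its coboundary matrices have entries $0,\pm1$, and their size is bounded in terms of $L$. Only finitely many such matrices exist. We may therefore choose $M$, depending on $L$, so that $\cZ^k(x,r)$ spans the real $k$-cocycles of this complex. Then the functional $c\mapsto S(W_rc)$ factors through $d$, and by the same finiteness it does so with a uniform bound. This gives numbers $b_\tau$, alternating in the $(k+1)$-simplex $\tau\in\Sigma$, such that
\[
 S_\sigma(1)=\sum_ab_{a\sigma}\quad(j=k),\qquad\abs{b_\tau}\lesssim r^{-k}\mu(B(x,r))^{1/p}A .
\]

We now construct normal $(k+1-j)$-currents $Y_\sigma$, alternating in $\sigma\in\Sigma$, by descending induction on $j$. For $j=k+1$, let $Y_\sigma$ be $b_\sigma$ times the normalized indicator function of an $r$-ball centered at a chosen vertex of $\sigma$. For $j\le k$, we require
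\begin{equation}\label{eq:zigzag}
 \partial Y_\sigma=S_\sigma-\sum_aY_{a\sigma}.
\end{equation}
The right-hand side is a cycle. For $j=k$, this follows from the choice of $b$. For $j<k$, its boundary is $\sum_{a,a'}Y_{a'a\sigma}$, which vanishes by alternation. Hence Lemma \ref{lem:dual}(b) provides $Y_\sigma$. Inductively, $\norm{Y_\sigma}_q\lesssim r^{1-j}A$, and $Y_\sigma$ vanishes outside $B(a,C_0r)$ for every vertex $a$ of $\sigma$. Here $C_0\ge2$ does not depend on $L$, so we may take $L=C_0+1$.

Let $Y$ be the sum of $Y_a$ over $a\in N_r\cap B(x,Lr)$, and sum \eqref{eq:zigzag} over these vertices. In $B(x,r)$, the currents $S_a$ add up to $S$, and the terms $Y_{a'a}$ with $a'\notin B(x,Lr)$ vanish. The remaining terms $Y_{a'a}$ cancel in pairs. Thus $\partial Y=S$ in $B(x,r)$.
\end{proof}

Next we show that periods detect cohomology.

\begin{lemma}\label{lem:detect}
Let $s$ be small, and let $V$ and $U$ be open sets with $B(V,s)\subset U$. Let $F$ be an alternating $s$-cocycle in $V$ whose class in $H^k_c(U;\R)$ is nonzero. Then there is a normal $k$-current $T$ which is closed in $V$ and satisfies $\per_T[F]\ne0$. If $F$ is integer-valued, then this period is an integer. If $U$ is a ball of radius at most $Cs$, then $\norm{T}_q\lesssim s^k\mu(U)^{-1/p}$.
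\end{lemma}

\begin{proof}
Let $r=s/C_1$ for a large constant $C_1$. Let $K'\subset K_r$ be the subcomplex spanned by the vertices outside $B(V,s/2)$. Then $F$ restricts to a cocycle of the pair $(K_r,K')$.

This cocycle is not a coboundary. Indeed, near the diagonal, $F-F\circ\pi_r$ is up to sign the coboundary of the prism cochain
\[
 \sum_i(-1)^iF(x_0,\dots,x_i,\pi_rx_i,\dots,\pi_rx_{k-1}),
\]
which has compact support in $V$. If $F=db$ on $K_r$ with $b=0$ on $K'$, then $F\circ\pi_r=d(b\circ\pi_r)$ near the diagonal, and $b\circ\pi_r$ has compact support in $U$. This would make the class of $F$ in $H^k_c(U;\R)$ zero.

Consequently there is an integral chain $\zeta$, made of simplices not in $K'$, such that $\partial\zeta$ lies in $K'$ and $F(\zeta)\ne0$. We may choose $\zeta$ from any integral basis of the relative cycles. Since all its vertices lie in $U$, we may thus bound its coefficients in terms of the cardinality of $N_r\cap U$. Apply Lemma \ref{lem:simplices} to $K_r$ with the balls $B(a,r)$, and let $T=T_\zeta$. If $C_1$ is large, then $\partial T=T_{\partial\zeta}$ vanishes in $V$. The norm bound follows from Lemma \ref{lem:simplices}.

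It remains to show that $T(W_rF)=F(\zeta)$. Define a chain map $\gamma$ from $K_r$ to the full simplex on $N_r$ by requiring $c(\gamma\sigma)=T_\sigma(W_rc)$ for all alternating $c$. Both $\gamma$ and the inclusion preserve the augmentation. Both send $\sigma$ into the full simplex on $N_r\cap B(\sigma,Cr)$, which is acyclic. The acyclic carrier theorem gives a chain homotopy $\Gamma$ between them with the same carrier. Thus
\[
 T(W_rF)=F(\gamma\zeta)=F(\zeta)+dF(\Gamma\zeta)+F(\Gamma\partial\zeta).
\]
If $C_1$ is large, all tuples here have diameter at most $s$, and those in $\Gamma\partial\zeta$ lie outside $V$. Hence the last two terms vanish.
\end{proof}

The following lemma is the only step in the proof of Theorem \ref{thm:main} that uses local contractibility.

\begin{lemma}\label{lem:quantize}
Suppose that $X$ is locally contractible, and let $V\Subset U$ be open. Then there is $g\in L^q(X)$ such that
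\[
 r^k\le\int_{B(x,\Lambda r)}g\,d\mu
\]
whenever $B(x,\Lambda r)\subset V$ and some $z\in\cZ^k(x,r)$ has a nonzero class in $H^k_c(U;\R)$.
\end{lemma}

\begin{proof}
Choose an open $V'$ with $V\Subset V'\Subset U$. We first recall why the image of $H^k_c(V;\Z)$ in $H^k_c(V';\Z)$ is finitely generated. As $X$ is doubling, it is finite-dimensional and embeds topologically in some $\R^N$. By local contractibility, there is a retraction $\rho\colon P\to X$ from a compact polyhedral neighborhood $P$; see \cite[Theorem A.7]{Ha}. After subdividing $P$, we find a subcomplex $P_0$ with $X\setminus V'\subset P_0\subset\rho^{-1}(X\setminus\overline V)$. The inclusion $(X,X\setminus V')\to(X,X\setminus V)$ then factors through the finite pair $(P,P_0)$, which proves the assertion.

It follows that the image $E$ of $H^k_c(V;\R)$ in $H^k_c(V';\R)$ is finite-dimensional. Let $\iota\colon E\to H^k_c(U;\R)$ be the natural map. Since $H^k_c(U;\R)=H^k_c(U;\Z)\otimes\R$, it also follows that the image of $H^k_c(V;\Z)$ is a lattice in $\iota(E)$. We choose a norm on $\iota(E)$ in which nonzero lattice points have length at least one.

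By Lemma \ref{lem:detect}, an element of $E$ lies in $\ker\iota$ if every normal current closed in $V'$ has zero period on it. As $E$ is finite-dimensional, there are finitely many such currents $T_1,\dots,T_m$ with
\[
 \abs{\iota\xi}\le\sum_i\abs{\per_{T_i}\xi}\qquad\text{for all }\xi\in E.
\]
For $\xi=[z]$, the left-hand side is at least one. By \eqref{eq:periodbound}, the claim holds with $g=C\sum_i\abs{T_i}$.
\end{proof}

\section{Rectifiability}

Let $G_k$ be the essential union of the sets $\{T\ne0\}$ over all normal $k$-currents $T$. That is, $G_k$ is a countable union of such sets which contains each of them up to a null set. Then $G_0=X$, and $G_k=\emptyset$ for large $k$. The sets
\[
 E_n=G_n\setminus\bigcup_{k>n}G_k
\]
partition $X$, and every normal current of dimension greater than $n$ vanishes a.e.\ on $E_n$.

\subsection{Proof of Theorem \ref{thm:main}}

The central step is a lower density bound.

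\begin{prop}\label{prop:density}
Suppose that $X$ is locally contractible and $\mu(E_n)>0$. Then $1\le n\le\dim X$, and
\begin{equation}\label{eq:lower}
 \liminf_{r\to0}r^{-n}\mu(B(x,r))>0
\end{equation}
for a.e.\ $x\in E_n$.
\end{prop}

\begin{proof}
\emph{Step 1.} Let $S$ be a normal $n$-current which is closed in an open set $U$. We prove \eqref{eq:lower} for a.e.\ $x\in E_n\cap U$ with $S(x)\ne0$.

Since countably many choices suffice, we may fix an open set $V\Subset U$ and a form $\alpha=d\phi_1\wedge\dots\wedge d\phi_n$, and consider only points $x\in E_n\cap V$ at which $J=\langle S,\alpha\rangle$ is nonzero. Let $g$ be given by Lemma \ref{lem:quantize}. We may assume that $x$ is a density point of $E_n$ and a Lebesgue point of $J$, $\abs{S}^q$, and $g$. In this proof, constants may also depend on $x$ and $\alpha$.

Let $B=B(x,r)$, and suppose that $S(W_rz)=0$ for all $z\in\cZ^n(x,r)$. Let $Y$ be the current given by Lemma \ref{lem:fill}. It has dimension $n+1$, so it vanishes a.e.\ on $E_n$. Let $\chi(y)=(1-\abs{y-x}/r)_+$. If $r$ is small enough, then
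\[
 \mu(B)\lesssim\Bigl|\int\chi J\,d\mu\Bigr|=\abs{Y(d\chi\wedge\alpha)}\lesssim\frac{\norm{Y}_q}{r}\,\mu(B\setminus E_n)^{1/p}\lesssim\mu(B)^{1/q}\mu(B\setminus E_n)^{1/p}.
\]
This is impossible for small $r$, because $x$ is a density point of $E_n$.

Hence for every sufficiently small $r$, some $z\in\cZ^n(x,r)$ has $\per_S[z]\ne0$. The class of $z$ in $H^n_c(U;\R)$ is then nonzero. In particular $n\le\dim X$, and Lemma \ref{lem:quantize} gives $r^n\le\int_{B(x,\Lambda r)}g\,d\mu\lesssim\mu(B)$.

\emph{Step 2.} Let $Z\subset E_n$ have positive measure. We find $S$ and $U$ as in Step 1 such that $S\ne0$ on a subset of $Z\cap U$ of positive measure.

There is a normal $n$-current $T$ that does not vanish a.e.\ on $Z$. If $n=0$, we take $S=T$. Otherwise, let $x\in Z$ be a Lebesgue point of $\mathbf 1_Z\abs{T}^q$ and of $\abs{\partial T}^q$ with $T(x)\ne0$, and let $U=B(x,r)$. For every $z\in\cZ^{n-1}(x,r)$, we have $\partial T(W_rz)=T(W_rdz)=0$. By Lemma \ref{lem:fill}, there is a normal $n$-current $Y$ with $\partial Y=\partial T$ in $U$ and $\norm{Y}_q\lesssim r\mu(U)^{1/q}$. On the other hand, $\norm{T}_{L^q(Z\cap U)}\gtrsim\mu(U)^{1/q}$. For small $r$, the current $S=T-Y$ thus has the required properties.

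Taking $Z=E_n$ shows that $n\le\dim X$. The subset of $E_n$ where \eqref{eq:lower} fails is null, since otherwise we could take it as $Z$ and contradict Step 1. Finally, $n\ne0$, because $\mu$ has no atoms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $n\ge1$, a normal $n$-current $T$, and a Lipschitz map $\Phi=(\phi_1,\dots,\phi_n)\colon X\to\R^n$. Put $J=\langle T,d\phi_1\wedge\dots\wedge d\phi_n\rangle$, and let $E$ be the set of points of $E_n$ where $J\ne0$ and \eqref{eq:lower} holds. By Proposition \ref{prop:density}, countably many such sets cover almost all of $X$, so it suffices to treat $E$. By the $5r$-covering lemma, $E$ has $\sigma$-finite $\cH^n$-measure. Constants may now depend on $\Phi$.

Let $\mathcal F$ be the set of $1$-Lipschitz functions on $X$ that are bounded by $\diam X$, and let $\nu=\Phi_\#((\abs{T}+\abs{\partial T})\mu)$. For $f\in\mathcal F$ and $\psi\in C^1_c(\R^n)$, we test $\partial T$ with $f\,(\psi\circ\Phi)\bigwedge_{j\ne i}d\phi_j$ and use the chain rule. This gives
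\[
 \Bigl|\int(\partial_i\psi\circ\Phi)\,fJ\,d\mu\Bigr|\lesssim\int\abs{\psi}\,d\nu .
\]
Thus $\Phi_\#(fJ\mu)=u_f\,dy$ for a function $u_f\in BV(\R^n)$ with $\abs{Du_f}\lesssim\nu$. Approximating the sign of $J$ by Lipschitz functions, we see that $\Phi_\#(\abs{J}\mu)$ is absolutely continuous. Its maximal function is therefore finite at $\Phi(x)$ for a.e.\ $x\in E$. Since $\Phi(B(x,r))\subset B(\Phi(x),Cr)$, we conclude that
\begin{equation}\label{eq:upper}
 \limsup_{r\to0}r^{-n}\mu(B(x,r))<\infty\qquad\text{for a.e.\ }x\in E.
\end{equation}

Next we disintegrate $J\mu=\int T_y\,dy$, where $T_y$ is a finite signed measure on $\Phi^{-1}(y)$ and $\abs{J}\mu=\int\abs{T_y}\,dy$. Then $u_f(y)=T_y(f)$ for a.e.\ $y$. Let $\mathcal M\nu$ be the maximal function of $\nu$, which is finite a.e. The standard pointwise inequality for $BV$ functions gives
\begin{equation}\label{eq:slices}
 \abs{T_y(f)-T_{y'}(f)}\lesssim\abs{y-y'}\,(\mathcal M\nu(y)+\mathcal M\nu(y'))
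\end{equation}
for $y,y'$ outside a null set. Since $\mathcal F$ is separable in the uniform norm, one null set works for all $f\in\mathcal F$.

By Eilenberg's inequality \cite[2.10.25]{Fe}, the set $E\cap\Phi^{-1}(y)$ is countable for a.e.\ $y$. Hence $\mu$-a.e.\ $x\in E$ is an atom of $T_{\Phi(x)}$. We may thus cover almost all of $E$ by countably many sets $F$ of the following kind: $\Phi(F)$ avoids the null set above, and there are $\eps,\delta>0$ such that $\diam F<\delta$ and, for all $x\in F$,
\[
 \abs{T_{\Phi(x)}}(\{x\})\ge3\eps,\quad\abs{T_{\Phi(x)}}(B(x,2\delta)\setminus\{x\})\le\eps,\quad\mathcal M\nu(\Phi(x))\le1/\eps .
\]
Given $x,x'\in F$, let $f=(\abs{x-x'}-\abs{x-\cdot\,})_+$. Then
\[
 \abs{T_{\Phi(x)}(f)}\ge2\eps\abs{x-x'},\qquad\abs{T_{\Phi(x')}(f)}\le\eps\abs{x-x'}.
\]
Now \eqref{eq:slices} gives $\eps^2\abs{x-x'}\lesssim\abs{\Phi(x)-\Phi(x')}$. Thus $\Phi$ is bi-Lipschitz on $\overline F$.

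Up to a null set, $E\cap\overline F$ is a countable union of compact sets $F_i$ on which the densities in \eqref{eq:lower} and \eqref{eq:upper} are bounded away from $0$ and $\infty$. By the density theorems for Hausdorff measure \cite[2.10.19]{Fe}, $\mu$ and $\cH^n$ are comparable on each $F_i$. This proves (i) and (ii).

Finally, on $F_i$ every Lipschitz function has the form $\psi\circ\Phi$ with $\psi$ Lipschitz. Outside a set of arbitrarily small measure, $\psi$ agrees with a $C^1$ function. By locality and the chain rule, $d\phi_1,\dots,d\phi_n$ span $T^*X$ a.e.\ on $F_i$. Since $J\ne0$ there, the currents $T\res(d\phi_{j_1}\wedge\dots\wedge d\phi_{j_{n-k}})$ span $\wedge^kT^*X$ a.e.\ on $F_i$ for $k\le n$. Their Lipschitz multiples are normal, so they annihilate $\cN^k$. Hence every element of $\cN^k$ vanishes a.e.\ on $F_i$, and $\cN^k=\{0\}$.
\end{proof}

\subsection{Manifolds}

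We use the following lower bound of Kinneberg \cite{Ki}: on a closed, connected, doubling, linearly locally contractible $n$-manifold, $\cH^n(B(x,r))\gtrsim r^n$ for all $r\le\diam X$.

\begin{proof}[Proof of Theorem \ref{thm:manifold}]
We work inside a topological chart $U_0\cong\R^n$. For nonempty connected open sets $V\subset U_0$ we have $H^n_c(V;\Z)\cong\Z$, and inclusions between such sets induce isomorphisms.

Let $S$ be a normal $n$-current which is closed in such a $V$, and whose period on a generator has absolute value at least one. By Lemma \ref{lem:detect} and rescaling, such a current exists whenever $V\Subset U_0$. We claim that for every $x\in V$ and every sufficiently small $r$,
\begin{equation}\label{eq:manifoldperiod}
 \abs{\per_S[z]}\ge1\qquad\text{for some }z\in\cZ^n(x,r).
\end{equation}
Otherwise all these periods vanish, and Lemma \ref{lem:fill} gives $S=\partial Y$ in $B(x,r)$. Then $S(W_{r'}F)=Y(W_{r'}dF)=0$ for every cocycle $F$ in $B(x,r)$ and all small $r'$. This is a contradiction, since $H^n_c(B(x,r);\Z)$ maps onto $H^n_c(V;\Z)$.

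By \eqref{eq:manifoldperiod}, \eqref{eq:periodbound}, and the $5r$-covering lemma,
\begin{equation}\label{eq:hausdorff}
 \cH^n\lesssim\abs{S}\mu\qquad\text{on }V.
\end{equation}
Covering $X$ by finitely many such sets, we obtain $\cH^n=\vartheta\mu$ with $\vartheta\in L^q(X)$. In particular, $\cH^n(X)<\infty$.

The sets $E_k$ with $k>n$ are null by Proposition \ref{prop:density}. Let $k<n$, let $B=B(x,\Lambda r)$ with $r$ small, and take $z$ as in \eqref{eq:manifoldperiod}. We apply Lemma \ref{lem:detect} to $z\circ\pi_r$ and the sets $B\subset2B$. It gives an $n$-current $T$, which necessarily vanishes a.e.\ on $E_k$, such that
\[
 1\le\abs{\per_T[z]}\lesssim r^{-n}\norm{T}_q\,\mu(B\setminus E_k)^{1/p}\lesssim\bigl(\mu(B\setminus E_k)/\mu(B)\bigr)^{1/p}.
\]
Thus $E_k$ has no density points. Hence $E_n$ has full measure, and (i) follows from the proof of Theorem \ref{thm:main}.

For (ii), let $x\in X$ and let $s$ be small, so that all balls below lie in one chart $U_0$. Consider the oriented chains on subsets $\sigma\subset X$ that have at most $n+2$ points and diameter at most $s$. By linear local contractibility and induction on dimension, there is a chain map $\Delta$ from these to integral singular chains which fixes points and places $\Delta\sigma$ within distance $C\diam\sigma$ of $\sigma$. Let $u$ be a singular cocycle generating $H^n(X,X\setminus\{x\};\Z)$. Then $F=u\circ\Delta$ is an alternating integral $s$-cocycle in $B(x,Cs)$.

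The isomorphism from Alexander--Spanier to singular cohomology evaluates $F$ on the vertices of small singular simplices. By the same induction, taking vertices and then applying $\Delta$ is chain homotopic to the identity through small chains. So $F$ corresponds to $u$, and it represents a generator of $H^n_c(U_0;\Z)$.

The ball $B(x,Cs)$ lies in one component $V$ of a ball $B(x,C's)$. Lemma \ref{lem:detect} gives a current $S$ which is closed in $B(x,C's)$, has a nonzero integer period on $[F]$, and satisfies $\norm{S}_q\lesssim s^n\mu(B(x,s))^{-1/p}$. For $B=B(x,s)$, we thus get from \eqref{eq:hausdorff} that
\[
 \mu(B)^{1/p}\norm{\vartheta}_{L^q(B)}\lesssim s^n .
\]
H\"older's inequality now gives $\cH^n(B)\lesssim s^n$. Together with Kinneberg's bound, this shows that $\cH^n(B)\approx s^n$. Finally, $w=1/\vartheta$ satisfies
\[
 \fint_Bw\,d\cH^n\,\Bigl(\fint_Bw^{-\frac1{p-1}}\,d\cH^n\Bigr)^{p-1}=\frac{\mu(B)\norm{\vartheta}_{L^q(B)}^p}{\cH^n(B)^p}\lesssim1 .
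\]
The estimates for large balls follow by compactness.
\end{proof}

\section{An unrectifiable example}

In this section we prove Theorem \ref{thm:example}.

\subsection{The space}

Let $\ell_j=4^{-j}$, and let $X_0=[0,1]^2$ with Lebesgue measure $\mu_0$. Given a complex $X_j$ of squares of side $\ell_j$, we subdivide each square into $16$ equal squares and consider the central $2\times2$ block $D$. Let $\tilde D\to D$ be the double cover branched at the center, so that $\tilde D$ is a disk made of eight squares. We remove the interior of $D$ and attach $\tilde D$ by the double covering $\partial\tilde D\to\partial D$. This defines $X_{j+1}$ and a projection $X_{j+1}\to X_j$. We lift $\mu_j$ to a measure $\mu_{j+1}$ by giving equal weight to the points of each fiber.

Every polygonal path in $X_j$ has two lifts of the same speed, which at each time make up the whole fiber. In the path metric of $X_{j+1}$, the fibers have diameter at most $2\ell_{j+1}$. The path metrics therefore increase to a metric on the inverse limit $X$, which exceeds that of $X_j$ by at most $\ell_j$. The space $X$ is compact and geodesic. Let $\mu$ be the limit measure, and let $z=(z^1,z^2)\colon X\to X_0$ be the projection.

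The blocks $D$ avoid the $1$-skeleton of $X_j$. By induction, at most eight squares meet at any vertex of $X_j$, they can be chained through edges at that vertex, and their masses differ by a factor of at most two. It follows that $\mu(B(x,\ell_j))$ is comparable to the mass of a square of $X_j$ below $x$. This mass is $16^{-j}2^{-b}$, where $b$ counts the steps at which the square was doubled. Hence $\mu$ is doubling. By the law of large numbers, $b/j\to1/4$ for a.e.\ $x$. The limit in Theorem \ref{thm:example} is therefore $2+\frac14\cdot\frac12=\frac{17}8$.

Let $\mathbb E_j$ denote averaging over the fibers of $X\to X_j$. Choosing one of the two lifts at random in each step, we lift a segment in $X_j$ to a random path in $X$ of the same speed, which at each time is distributed according to the fiber measure. If $f$ is Lipschitz on $X$, it follows that $\mathbb E_jf$ is Lipschitz on $X_j$ and that $\abs{\nabla\mathbb E_jf}\le\mathbb E_j(\Lip f)$ a.e., where the gradient is taken in the coordinates $z$. These gradients form a bounded martingale, and we let $df$ be its limit. This defines a cotangent structure with the frame $dz^1,dz^2$.

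\subsection{The Poincar\'e inequality}

For $k\in\{0,1\}$, we call a $k$-form on $X_j$ \emph{piecewise affine} if it has affine coefficients on the triangles of a triangulation refining the squares, and its pullbacks to common edges agree. Such forms can be integrated over segments, and they satisfy Stokes' theorem on each square. For a vertex $v$ of $X_j$, let $\operatorname{St}(v)$ be the union of the corner subsquares of side $\frac34\ell_j$ at $v$.

\begin{lemma}\label{lem:model}
Let $\alpha$ be a piecewise affine $k$-form on $X_j$, where $k\in\{0,1\}$. In each of the following cases there is a form $\beta$ with $\norm{\alpha-\beta}_{L^p(A)}\lesssim\ell_j\norm{d\alpha}_{L^p(A)}$.
\begin{enumerate}[label=(\alph*)]
\item $A=\operatorname{St}(v)$. Here $\beta$ is constant if $k=0$, and $\beta=du$ with $u$ Lipschitz if $k=1$.
\item $A=\tilde D$ is a block created in the last step, and $\alpha$ is odd under its deck transformation, with zero pullback to $\partial\tilde D$. Here $\beta=0$ if $k=0$, and $\beta=du$ with $u$ Lipschitz and zero on $\partial\tilde D$ if $k=1$.
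\end{enumerate}
\end{lemma}

\begin{proof}
We may rescale so that $\ell_j=1$, and use Lebesgue measure on each square. For $k=0$, we apply the ordinary Poincar\'e inequality on at most eight squares chained through edges. In case (b), the mean of $\alpha$ is zero.

For $k=1$, we place the origin at $v$ or at the center of $\tilde D$, and let $u(y)=\int_{[0,y]}\alpha$. By Stokes' theorem on triangles with a vertex at the origin, $u$ is Lipschitz and
\[
 \abs{du-\alpha}^p(y)\le\Bigl(\abs{y}\int_0^1t\abs{d\alpha}(ty)\,dt\Bigr)^p\le\abs{y}^{p-2}\int_0^{\abs{y}}\abs{d\alpha}^p\Bigl(\frac{sy}{\abs{y}}\Bigr)\,s\,ds
\]
for a.e.\ $y$. Integrating in polar coordinates gives $\norm{du-\alpha}_{L^p(A)}\lesssim\norm{d\alpha}_{L^p(A)}$. This proves (a).

In case (b), the same pointwise bound holds for the tangential component at a.e.\ point of $\partial\tilde D$. Thus $b=u|_{\partial\tilde D}$ satisfies $\norm{b'}_{L^p(\partial\tilde D)}\lesssim\norm{d\alpha}_{L^p(A)}$. Since $b$ is odd and $\partial\tilde D$ is a single circle, we also have $\norm{b}_{L^p}\lesssim\norm{b'}_{L^p}$. The $1$-homogeneous extension $\hat b$ of $b$ therefore satisfies $\norm{d\hat b}_{L^p(A)}\lesssim\norm{d\alpha}_{L^p(A)}$, and we replace $u$ by $u-\hat b$.
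\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
It remains to verify \eqref{eq:PI} for $k\le2$. Suppose first that $k\le1$. A Lipschitz function $f$ on $X$ is the uniform limit of the functions $\mathbb E_if$, and the differentials converge boundedly a.e. In the same sense, $\mathbb E_if$ is the limit of its piecewise linear interpolants on the standard triangulations of finer grids. We may thus assume that $\omega$ is piecewise affine on some $X_i$, for a triangulation pulled back from $X_0$. Each $\mathbb E_j\omega$ is then piecewise affine on $X_j$, and $d\mathbb E_j\omega=\mathbb E_jd\omega$.

Let $B$ be a ball of radius $r\le1/4$, and choose $m$ with $\ell_m/16<r\le\ell_m/4$. The projection of $B$ to $X_m$ lies in some $\operatorname{St}(v)$. We write $\omega$ as the finite sum
\[
 \omega=\mathbb E_m\omega+\sum_{j>m}(\mathbb E_j\omega-\mathbb E_{j-1}\omega).
\]
We apply Lemma \ref{lem:model}(a) to the first term. The $j$th difference vanishes outside the blocks created in step $j$, and Lemma \ref{lem:model}(b) applies to it on each of these blocks. When $k=1$, the resulting functions $u$ extend to Lipschitz functions on $X_m$ and $X_j$, respectively, in the second case by zero. We pull them back to $X$.

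The preimages in $X$ of $\operatorname{St}(v)$ and of the blocks that meet the projection of $B$ all lie in $CB$. Adding up the forms $\beta$ and using Jensen's inequality, we obtain
\[
 \inf_\beta\norm{\omega-\beta}_{L^p(B)}\lesssim\sum_{j\ge m}\ell_j\norm{d\omega}_{L^p(CB)}\lesssim r\norm{d\omega}_{L^p(CB)}.
\]

For $k=2$, it suffices by Lemma \ref{lem:dual}(b) to show that every $2$-cycle $u\,dz^1\wedge dz^2$ is zero. Testing with $df\wedge dz^1$ and $df\wedge dz^2$ gives $\int(\mathbb E_ju)\nabla f\,d\mu_j=0$ for all Lipschitz $f$ on $X_j$. For $j=0$, this forces $\mathbb E_0u$ to be constant, and the choice $f=z^1$ shows that the constant is zero. Suppose that $\mathbb E_{j-1}u=0$. Then $\mathbb E_ju$ vanishes outside the new blocks and is odd on each of them. It is also constant on each block, because the interior of $\tilde D$ with the center removed is a connected flat surface. Hence $\mathbb E_ju=0$ for all $j$, and $u=0$.
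\end{proof}

\end{document}
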